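\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\QD}{\mathrm{QD}}
\newcommand{\QS}{\mathrm{QS}}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\mSLE}{\mathrm{mSLE}}
\newcommand{\Wd}{\mathrm{Weld}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thma}{Theorem A}

\title{Multiple SLE and the Polyakov measure\\ via conformal welding of bordered surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
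\maketitle

\begin{abstract}
Sun and Yu proved that welding quantum disks along a planar link pattern gives a Liouville field on the disk decorated by multiple $\SLE_\kappa$, for $\kappa\in(0,4)$. We extend this to every link pattern on every compact oriented surface with boundary, and to all $\kappa\in(0,4]$. The law of the random moduli is determined up to a constant. It is the product of the Liouville and SLE partition functions with the Polyakov measure, which we write in terms of the Selberg zeta function. We also prove that the $\SLE_\kappa$ partition function of any bordered surface is finite for $\kappa\le4$, which answers a question of Lawler.
\end{abstract}

\section{Introduction}

Conformal welding links Schramm--Loewner evolution (SLE), Liouville quantum gravity (LQG) and Liouville conformal field theory (LCFT). Sheffield~\cite{She16} found that two LQG surfaces glued by boundary length meet along an SLE curve. Ang, Holden and Sun~\cite{AHS23,AHS24} proved a finite volume version and expressed it through LCFT. Sun and Yu~\cite{SY23} then studied gluings whose conformal structure is random. By their main theorem, for $\kappa\in(0,4)$, quantum disks glued into a larger disk carry a Liouville field and a multiple $\SLE_\kappa$, and the pure partition function enters the law of the marked points.

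Later work treats $\kappa\in(4,8)$ on the disk~\cite{AHSY23} and radial configurations~\cite{AY24}. For several models on the annulus, the law of the modulus has been computed from exact formulas in LCFT~\cite{ARS22,DHTY26}. In general, Polyakov's theory~\cite{Pol81,GRV19} predicts a product of matter, Liouville and ghost partition functions; see~\cite[Section 4.3]{HS25}. To our knowledge, this has not been established for a welding with more complicated topology than the annulus. We prove it for weldings along arcs, in any genus and with any number of boundary components.

Sections~\ref{s:sle} and~\ref{s:lqg} introduce the objects, and Section~\ref{s:results} states the results. After the preliminaries of Section~\ref{s:pre}, we bound the SLE partition function in Section~\ref{s:finite} and weld two critical disks in Section~\ref{s:critical}. Section~\ref{s:schiffer} contains variational formulas, and Section~\ref{s:proof} proves the main theorem.

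\subsection{Schramm--Loewner evolution}\label{s:sle}

Throughout,
\[
\gamma\in(0,2],\quad \kappa=\gamma^2,\quad Q=\frac2\gamma+\frac\gamma2,\quad \beta=\gamma-\frac2\gamma,\quad b=\frac{6-\kappa}{2\kappa},\quad c=25-6Q^2 .
\]
Let $S$ be a compact connected oriented surface with nonempty boundary. Its fundamental group is free, of rank $r$ say. A \emph{link pattern} $\alpha$ consists of $N\ge1$ disjoint simple arcs that meet $\partial S$ exactly at their endpoints. Fix free generators of the deck group and a lift of each arc to the universal cover.

Let $G=\mathrm{PSL}_2(\bbR)$. Give $S$ a conformal structure and uniformize its universal cover by $\bbH$. The generators become $A=(A_1,\dots,A_r)\in G^r$, and the endpoints of the lifted arcs become $x=(x_1,\dots,x_{2N})\in(\partial\bbH)^{2N}$. The pairs $\tau=(A,x)$ that arise form an open set $T$. The quotient $T/G$ is the Teichm\"uller space of $S$ with these marked points, and it is connected. We write $\Gamma$ for the group generated by $A$, $\Lambda$ for its limit set, and $\Sigma=\Sigma_A=(\overline\bbH\setminus\Lambda)/\Gamma$. We discard the null set where some $x_j=\infty$.

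Let $\mathcal X_\tau$ be the set of systems $\eta=(\eta_1,\dots,\eta_N)$ of disjoint simple arcs in $\Sigma$ such that $\eta_e$ lifts to a crosscut from $x_{2e-1}$ to $x_{2e}$. This is a single isotopy class~\cite{Eps66}. A \emph{system of tubes} consists of disjoint, simply connected, relatively open sets $U_e\supset\eta_e$, for some $\eta\in\mathcal X_\tau$. Write $m_\Sigma$ for the Brownian loop measure~\cite{LW04}, and $m_\Sigma(B,B')$ for the mass of loops that hit both $B$ and $B'$. Following Lawler~\cite{Law09,Law11} and~\cite{KL07,JL18}, \emph{multiple SLE} is the measure on $\mathcal X_\tau$ given in each system of tubes by
\begin{equation}\label{e:msle}
\mSLE_\tau(d\eta)=\exp\Big(-\frac c2\,m_\Sigma\big(\eta,\Sigma\setminus{\textstyle\bigcup_e}U_e\big)\Big)\prod_{e=1}^N\SLE_{U_e}(d\eta_e).
\end{equation}
Here $\SLE_U$ is chordal $\SLE_\kappa$ in $U$ with total mass $H_U^b$. The boundary Poisson kernel $H_U$ is normalized by $H_\bbH(x,y)=(x-y)^{-2}$ and is computed at the lifted endpoints. The \emph{partition function} is $\mathcal Z_\alpha(\tau)=|\mSLE_\tau|$.

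\subsection{Liouville quantum gravity surfaces and conformal welding}\label{s:lqg}

Let $\LF_\Sigma$ be the law of the Liouville field $\phi$ on $\Sigma$, normalized as in Definition~\ref{d:lf}. Let $\nu_\phi$ be its quantum boundary length measure, which is the critical measure if $\gamma=2$. We write $\LF_\tau$ for the Liouville field on $\Sigma_A$ with a $\beta$-insertion at every $x_j$.

For $h\in\Gamma\setminus\{1\}$, let $q_h\in(0,1)$ be the derivative of $h$ at its attracting fixed point. The Selberg zeta function is
\[
\zeta_A(s)=\prod_{[h]}\prod_{n\ge0}(1-q_h^{s+n}),\qquad s\ge1,
\]
where $[h]$ runs over primitive conjugacy classes, with $[h]$ and $[h^{-1}]$ both counted. Represent a basis of $H^1(\Sigma;\mathbb Z)$ by harmonic one-forms $\omega_1,\dots,\omega_r$ whose normal components vanish on $\partial\Sigma$, and let $\Omega_A$ be their Gram matrix in $L^2$. Put
\begin{equation}\label{e:rho}
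\rho(A)=\frac{\zeta_A(2)}{\zeta_A(1)^{13}}\,\sqrt{\det\Omega_A},
\end{equation}
with $\rho=1$ if $r=0$. We call $\rho(A)\,dA$ the \emph{Polyakov measure}, where $dA$ is Haar measure on $G^r$.

If $M$ is a $G$-invariant measure, $M/G$ denotes the measure on orbits from which $M$ is recovered by applying a Haar distributed element of $G$. We call $M$ the \emph{uniform embedding} of $M/G$. For a surface $F$ with $n\ge2$ marked boundary points, define $T(F)$ in the same way as $T$, and set
\[
\QS_F=\Big[1_{(A,s)\in T(F)}\,\rho(A)\,dA\;\LF_{\Sigma_A}(d\phi)\,\nu_\phi(ds_1)\cdots\nu_\phi(ds_n)\Big]\Big/G .
\]
When $F$ is a disk we write $\QD_n$. For $\gamma<2$ this is a constant multiple of the usual quantum disk with $n$ boundary points~\cite[Theorem 1.2]{AHS24}.

The \emph{faces} of $\alpha$ are the components of $S$ cut along $\alpha$. The boundary of a face alternates between \emph{arc sides} and \emph{free sides}, and we mark the corners. For $\ell\in\bbR_+^N$, define $\QS_F(\ell)$ by sampling only the first corner of each arc side from $\nu_\phi$. If the side belongs to the arc $e$, its second corner is placed at quantum distance $\ell_e$ from the first. This is a disintegration of $\QS_F$ over the lengths, and it makes sense even if both sides of an arc belong to $F$. Gluing the sides of each arc by quantum length, we set
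\[
\Wd_\alpha=\int_{\bbR_+^N}\Wd\Big(\prod_F\QS_F(\ell)\Big)\,d\ell .
\]
This is a measure on $G$-orbits of triples $(\tau,\phi,\eta)$. The case of one arc in a disk is known for $\gamma<2$.

\begin{thma}[{\cite[Theorem 2.2]{AHS23} and \cite[Section 2]{AHS24}}]
Let $\gamma\in(0,2)$. The conformal welding of two samples from $\QD_2$ along one side a.e.\ exists, the interface is conformally removable, and for some $C\in(0,\infty)$,
\[
\Wd(\QD_2,\QD_2)=C\,\big[\LF_\bbH^{(\beta,x),(\beta,y)}\times\SLE_\bbH(x,y)\,dx\,dy\big]\big/G .
\]
\end{thma}

\subsection{Main results}\label{s:results}

\subsubsection{Multiple SLE on bordered surfaces}

\begin{theorem}\label{t:main}
Let $\gamma\in(0,2]$, and let $\alpha$ be any link pattern on any compact connected oriented surface with boundary. The conformal welding along $\alpha$ a.e.\ exists and is unique, and there is $C=C(\alpha,\gamma)\in(0,\infty)$ such that
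\begin{equation}\label{e:main}
\Wd_\alpha=C\,\bigg[1_{\tau\in T}\;\frac{\zeta_A(2)}{\zeta_A(1)^{13}}\sqrt{\det\Omega_A}\;dA\,dx\;\;\LF_\tau(d\phi)\times\mSLE_\tau(d\eta)\bigg]\bigg/G .
\end{equation}
\end{theorem}

If all faces are disks, the left side involves only ordinary quantum disks. If $S$ itself is a disk and $\gamma<2$, sending three marked points to $0,1,\infty$ gives~\cite[Theorem 1.1]{SY23}, apart from the value of the constant.

\subsubsection{Finiteness of the partition function}

\begin{theorem}\label{t:finite}
For $\kappa\in(0,4]$ and $\tau\in T$,
\begin{equation}\label{e:bound}
\mathcal Z_\alpha(\tau)\le\zeta_A(1)^{\min(c,0)/2}\prod_{e=1}^N|x_{2e}-x_{2e-1}|^{-2b}.
\end{equation}
Moreover, for fixed $\Sigma$ and fixed endpoints in $\partial\Sigma$, the sum of the partition functions over all isotopy classes is finite.
\end{theorem}

For one curve in a planar domain, this sum is the partition function of SLE in a multiply connected domain, whose finiteness was asked about in~\cite{Law09,Law11}. It was known for $\kappa\le8/3$ and for the annulus~\cite{Law11}. Aru and Bordereau~\cite{AB24} proved it for $\kappa=4$, and for $\kappa\in(8/3,4]$ when both endpoints lie on one boundary component.

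\subsubsection{Overview of the proof and related work}

Theorem~A lets us resample the field and the curve in two adjacent faces. This gives~\eqref{e:main} with an unknown measure $\lambda(d\tau)$ in place of $\rho\,dA\,dx$. Such resampling arguments come from~\cite{MS16,BPW21,ASY22}, and were used on the annulus in~\cite{ARS22,DHTY26}. A qualitative statement of this kind for general topology was announced in~\cite[Section 1.4]{SY23} as future work of Ang and Yu.

The main step is to identify $\lambda$. We delete a small hull from the boundary. The welding transforms simply when the hull is prescribed in the coordinate of a face, and SLE transforms simply when it is prescribed in the coordinate of $\Sigma$. Passing between the two coordinates produces $13/6$ times a Schwarzian derivative. This cancels against the Liouville and SLE central charges, whose sum is $26$. What remains is a system of first order equations for $\lambda$, which we solve by a telescoping sum on the Cayley tree of $\Gamma$.

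The view of the ghost as a Jacobian of conformal welding is due to Baverez and Jego~\cite{BJ25}, who treat a loop on the sphere. Products like~\eqref{e:rho} are classical in string theory~\cite{DP86,DFLS87}, and McIntyre and Takhtajan~\cite{MT06} computed their variations by Poincar\'e series. For Theorem~\ref{t:finite} we lift to the universal cover, as Lawler~\cite{Law11} did for the annulus, and use the sparsity of simple curves~\cite{BS85}.

\subsection{Future directions}

We do not compute the constant in~\eqref{e:main}, and we do not treat closed interfaces or $\kappa\in(4,8)$. At $\gamma=\sqrt{8/3}$ one expects $\QS_F$ to be the Brownian surface with the topology of $F$~\cite{HS25}. Theorem~\ref{t:main} gives $\QS_F$ the gluing property that this would require, but does not prove the identification.

\section{Preliminaries}\label{s:pre}

We use probabilistic language for $\sigma$-finite measures. Quantum lengths are computed in a Haar typical embedding. For a hull $K\subset\bbH$, the map $g_K:\bbH\setminus K\to\bbH$ satisfies $g_K(y)=y+t/y+O(y^{-2})$, and $t$ is the \emph{capacity} of $K$.

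\subsection{Fuchsian groups and frames}\label{s:frames}

The group $\Gamma$ is a Fuchsian Schottky group, and we use the following standard facts~\cite{Bor16}. The set $\Lambda$ is totally disconnected and has dimension less than one. Write $|h|$ for word length. If $\infty\notin\Lambda$ and $z\notin\Lambda\cup\Gamma\infty$, then for some $a>0$, locally uniformly in $(A,z)$,
\begin{equation}\label{e:schottky}
\sum_{|h|=n}|h'(z)|\le Ce^{-an},\qquad |h_2z-h_1^{-1}\infty|\ge a\ \text{ whenever $h_1h_2$ is a reduced product.}
\end{equation}
The sum of $q_h$ over conjugacy classes of length $n$ also decays exponentially. Thus $\zeta_A(s)$ is positive and smooth in $A$ for $s\ge1$, and its logarithm can be differentiated term by term.

A \emph{frame} is a $2$-jet $u\mapsto p_0+p_1u+p_2u^2$, $p_1>0$, of a parametrization of the boundary. A uniformization of a simply connected surface is determined by the frame that it sends to $u\mapsto-1/u$. In these terms, Haar measure is $p_1^{-3}dp_0\,dp_1\,dp_2$. This expression is invariant under every change of boundary chart $f$, since the induced map on jets has Jacobian $f'(p_0)^3$. Hence \emph{a uniform embedding is obtained by sampling a frame from a measure that is defined locally on the boundary of the universal cover}. A map of the form $y+O(1/y)$ preserves the frame at $\infty$.

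\subsection{Liouville conformal field theory on bordered surfaces}

Let $\mathsf N_\Sigma$ be the law of a free boundary Gaussian free field (GFF), for the form $(2\pi)^{-1}\int|\nabla f|^2$, plus a constant sampled from Lebesgue measure. Let $g$ be a smooth conformal metric. Its curvature measure $\varkappa_g$ is the Gauss curvature times area plus the geodesic curvature $k_g$ times boundary length. Let
\[
\mathsf D(g)=\det(\Delta_g)\exp\Big(\frac1{4\pi}\int_{\partial\Sigma}k_g\,ds\Big),
\]
where $\det(\Delta_g)$ is the zeta-regularized determinant with Dirichlet boundary conditions.

\begin{definition}\label{d:lf}
Sample $X$ from $\mathsf D(g)^{3Q^2}\exp(-\frac Q{2\pi}\int X\,d\varkappa_g)\,\mathsf N_\Sigma(dX)$. In a chart where $g=e^{2\sigma}|dz|^2$, set $\phi=X+Q\sigma$. Then $\LF_\Sigma$ is the law of $\phi$.
\end{definition}

This does not depend on $g$. Indeed, replace $g$ by $e^{2\sigma}g$ and $X$ by $X-Q\sigma$, and put $\mathcal S=\int|\nabla\sigma|^2+2\int\sigma\,d\varkappa_g$. The Cameron--Martin formula produces the factor $e^{Q^2\mathcal S/4\pi}$, while the Polyakov--Alvarez formula~\cite{OPS88} multiplies $\mathsf D(g)$ by $e^{-\mathcal S/12\pi}$.

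An insertion at a boundary point $x$ is defined in a chart by weighting with $\e^{\beta^2/4}e^{\beta\phi_\e(x)/2}$ and letting $\e\to0$, where $\phi_\e$ is the semicircle average. It has conformal weight $\frac\beta2(Q-\frac\beta2)=1-b$. By Girsanov's theorem, for any half-disk of radius $\e$ in the chart that contains no other insertion,
\begin{equation}\label{e:insert}
\LF^{(\beta,x)}_\Sigma\ \text{ is the image of }\ \e^{\beta^2/4}e^{\beta\phi_\e(x)/2}\,\LF_\Sigma\ \text{ under }\ \phi\mapsto\phi+\beta\log_+\frac{\e}{|\cdot-x|}.
\end{equation}

Let $O\subset\Sigma$ be relatively open, with piecewise smooth boundary and nonempty exterior. Write $\mathcal R_O$ for the probability kernel that resamples a Liouville field in $O$ given its values outside. The new field is a mixed boundary GFF plus a function determined by the boundary data and the insertions in $O$. In particular, $\mathcal R_O$ does not depend on the rest of the surface.

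\subsection{SLE and multiple SLE}

For simply connected $U'\subset U$ that agree near the endpoints, conformal restriction~\cite{LSW03,Law09} states that
\begin{equation}\label{e:res0}
\SLE_{U'}(d\eta)=1_{\eta\subset U'}\,e^{\frac c2m_U(\eta,U\setminus U')}\,\SLE_U(d\eta).
\end{equation}
This makes~\eqref{e:msle} consistent between systems of tubes. Splitting the loops in~\eqref{e:msle} according to whether they hit a boundary hull $K$, or a subfamily $\eta$ of the curves, gives
\begin{align}
\mSLE_{\Sigma\setminus K}(d\eta)&=1_{\eta\cap K=\emptyset}\,e^{\frac c2m_\Sigma(\eta,K)}\,\mSLE_\Sigma(d\eta),\label{e:res}\\
\mSLE_\Sigma(d\eta,d\eta')&=\mSLE_\Sigma(d\eta)\,\mSLE_{\Sigma\setminus\eta}(d\eta').\label{e:cascade}
\end{align}
Here each measure is restricted to the induced isotopy class, and both sides use the same charts at the endpoints.

\section{Finiteness of the SLE partition function}\label{s:finite}

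\begin{proof}[Proof of Theorem~\ref{t:finite}]
\emph{Step 1: Lift to $\bbH$.} Let $\tilde\eta_e$ be the lift of $\eta_e$ from $x_{2e-1}$ to $x_{2e}$. Let $E$ be the event that the curves $h\tilde\eta_e$, for $h\in\Gamma$ and $1\le e\le N$, are pairwise disjoint. For a contractible loop in $\Sigma$, let $n$ be the number of these curves hit by one lift of the loop. The contractible part of $m_\Sigma$ is the quotient of $m_\bbH$ by $\Gamma$. Applying~\eqref{e:res0} to the lifted tubes shows that the density of $\mSLE_\tau$ with respect to $\prod_e\SLE_\bbH(x_{2e-1},x_{2e})$ is
\begin{equation}\label{e:lift}
1_E\exp\Big(-\frac c2\,m_\Sigma(\text{non-contractible loops hitting }\eta)+\frac c2\,L\Big),
\qquad L=\int_{\text{contractible}}(n-1)_+\,dm_\Sigma .
\end{equation}
For primitive $h$, the loops in the free homotopy class of $h^j$ have mass $j^{-1}q_h^j/(1-q_h^j)$~\cite{WX24}. So the non-contractible loops have total mass $-\log\zeta_A(1)$, and~\eqref{e:bound} follows when $c\le0$.

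\emph{Step 2: The case $c>0$.} It suffices to prove $\bbE[1_Ee^{cL/2}]\le1$ for independent chordal $\SLE_\kappa$ curves $\tilde\eta_e$. Trace them one after another, each together with all its translates. On $E$, almost no loop is first reached by two lifts at the same time. Indeed, the parts of the loop near one lift determine the time at which that lift reaches it, and the remaining Brownian paths miss the corresponding point of the other lift. Therefore $L=\sum_eL_e$, where $L_e$ is the $m_\bbH$-mass of the loops that $\tilde\eta_e$ reaches strictly after some other lift does.

Condition on the curves preceding $\tilde\eta=\tilde\eta_e$. Take stopping times $0=t_0<t_1<\cdots\to\infty$ with gaps at most $\delta$, which include the hitting times of a sequence of circles shrinking to $x_{2e}$. Let $O_k$ be the union of all the other lifts as traced by time $t_k$. Let $p_k$ be the probability that a Brownian excursion from $\tilde\eta(t_k)$ to $x_{2e}$ in $\bbH\setminus\tilde\eta[0,t_k]$ avoids $O_k$. Let $l_k$ be the mass of loops that hit $O_k$ and are first reached by $\tilde\eta$ during $(t_k,t_{k+1}]$. Set
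\[
Y_k=1_{\tilde\eta[0,t_k]\cap O_k=\emptyset}\;p_k^{\,b}\exp\Big(\frac c2\sum_{j<k}l_j\Big).
\]
If the obstacle is frozen at $O_k$ during $[t_k,t_{k+1}]$, this expression evolves as the nonnegative restriction local martingale of~\cite[Section 5]{LSW03}. Replacing $O_k$ by $O_{k+1}$ at time $t_{k+1}$ can only decrease it, because $b>0$. So $(Y_k)$ is a nonnegative supermartingale with $Y_0\le1$.

If $\tilde\eta$ avoids the complete obstacle, then $\limsup_kp_k=1$ by~\cite[Lemma 6.2]{LSW03}. On this event $\lim_kY_k=\exp(\frac c2\sum_jl_j)$. Each loop counted by $L_e$ is counted by $\sum_jl_j$ once $\delta$ is small. By Fatou's lemma, the conditional expectation of $e^{cL_e/2}$ on this event is at most one. Applying this for $e=N,\dots,1$ proves~\eqref{e:bound}.

\emph{Step 3: Sum over classes.} Since~\eqref{e:bound} is a product, we may take $N=1$. Fix lifts $x,y$ of the endpoints, in a uniformization with $\infty\notin\Lambda\cup\Gamma\{x,y\}$. A class is specified by the element $h\in\Gamma$ such that its lift from $x$ ends at $hy$. In fixed charts it contributes at most $Ch'(y)^b|x-hy|^{-2b}\le C'e^{-ab|h|}$, by~\eqref{e:schottky}.

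Only polynomially many $h$ with $|h|\le n$ come from simple arcs, by the argument of~\cite{BS85}. Namely, cut $\Sigma$ into a polygon. A simple arc in minimal position crosses the cuts $O(n)$ times, and its class is determined by the number of segments joining each pair of sides, together with its first and last segments. Hence the sum converges.
\end{proof}

\section{Conformal welding of two critical quantum disks}\label{s:critical}

Holden and Powell~\cite{HP21} welded critical quantum wedges by letting $\gamma\uparrow2$. We use the same approach for disks.

\begin{proposition}\label{p:critical}
Theorem~A holds for $\gamma=2$. Moreover, as for $\gamma<2$, the side lengths of $\QD_n$ have joint density $CL^{-1-4/\gamma^2}$, where $L$ is their sum and $C\in(0,\infty)$.
\end{proposition}

\begin{proof}
Divide the subcritical length measures by a suitable multiple of $2-\gamma$. They then converge in probability to the critical measure~\cite{APS19}, \cite[Section 2]{HP21}. Let $X$ be a free boundary GFF on the disk, or the lateral part of one on a strip. If $I_1,\dots,I_k$ are compact boundary intervals lying in disjoint half-disks, then
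\begin{equation}\label{e:moment}
\limsup_{\gamma\uparrow2}\bbE\prod_j\nu_X(I_j)^p<\infty\qquad(0<p<1).
\end{equation}
Indeed, in each half-disk $X$ is a mixed boundary GFF plus a continuous Gaussian function, and these GFFs are independent. The suprema of the functions on the $I_j$ have all exponential moments. H\"older's inequality thus reduces~\eqref{e:moment} to the total mass of the chaos on the unit circle. Before rescaling, its $p$th moment is a constant times $\Gamma(1-p\gamma^2/4)/\Gamma(1-\gamma^2/4)^p$, where $\Gamma$ is Euler's function~\cite{Rem20}.

\emph{Step 1: The two faces.} The group $G$ acts simply transitively on positively ordered boundary triples. So we can realize $\QD_3$ on the unit disk by confining its marked points to three disjoint closed arcs $I_j$. Change variables from the additive constant to the total length $L$. Then $L$ has density proportional to $L^{1-4/\gamma^2}$, and the surface of unit length is obtained from $X$ weighted by
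\[
\nu_X(\partial\mathbb D)^{2Q/\gamma-3}\prod_{j=1}^3\nu_X(I_j)\le\prod_{j=1}^3\nu_X(I_j)^{2Q/3\gamma}\qquad(\gamma>\sqrt2).
\]
The last exponent tends to $2/3$, so the weights are uniformly integrable by~\eqref{e:moment}. This gives the stated density at $\gamma=2$. It also shows that the disks of unit length converge, jointly with their boundary measures.

Let $L_1,L_2$ be the lengths of the two free sides, and let $\mathsf k\ge0$ be nonzero and continuous, with compact support in $(0,\infty)^2$. The triple $(\ell,L_1,L_2)$ has density proportional to $\prod_i(\ell+L_i)^{-1-4/\gamma^2}$. It follows that $\mathsf k(L_1,L_2)\int\QD_2(\ell)\times\QD_2(\ell)\,d\ell$ converges weakly to its critical version, which is finite and nonzero.

\emph{Step 2: The welded disk.} By~\cite[Section 2]{AHS24}, the field on the right side of Theorem~A can be written on a strip as $Y+X+a$. Here $X$ is the lateral field, $a$ has law $Ce^{-(Q-\beta)a}da$, and $Y$ is a two-sided Brownian motion of variance $2$ and outward drift $-(Q-\beta)$, conditioned to stay negative. This identity concerns only Brownian motion with drift and uses only $\beta<Q$, so it also holds at $\gamma=2$.

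Let $L_i^0$ be the lengths at $a=0$. The integral of $\mathsf k(L_1,L_2)$ over $a$ is at most $C(L^0_1L^0_2)^{(Q-\beta)/\gamma}$, and this exponent tends to $1/2$. Split both sides of the strip into unit intervals. For each $u>0$, $\bbE\exp(u\sup_{[n,n+1]}Y)$ decays exponentially in $|n|$, uniformly for $\gamma$ near $2$. Subadditivity and~\eqref{e:moment} then bound $\bbE(L_1^0L_2^0)^{3/4}$ uniformly, and show that distant intervals contribute uniformly little length. So the law of the field and its boundary measure, weighted by $\mathsf k$, also converges to its critical version, which is finite and nonzero.

\emph{Step 3: Pass to the limit.} As $\kappa\uparrow4$, $\SLE_\kappa$ converges in law to $\SLE_4$ as a curve~\cite{KS17}. Uniformize each side of the curve using its two endpoints and the quantum midpoint of the free side. These maps converge locally uniformly, so the two fields converge as distributions. The constants in Theorem~A converge in $(0,\infty)$, because the total masses do. Since $\mathsf k$ is arbitrary, cutting the critical surface along $\SLE_4$ gives a multiple of $\int\QD_2(\ell)\times\QD_2(\ell)\,d\ell$.

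The quantum length measures on the two sides of an independent $\SLE_4$ agree for a critical wedge~\cite[Theorem 1.2]{HP21}, hence also here by local absolute continuity. Finally, $\SLE_4$ is a.s.\ conformally removable~\cite{KMS22}.
\end{proof}

\section{Schiffer variation and the Polyakov measure}\label{s:schiffer}

In this section we assume $\infty\notin\Lambda\cup\Gamma x$ and take $z\in\bbR\setminus(\Lambda\cup\Gamma x\cup\Gamma\infty)$. All estimates are locally uniform in $(\tau,z)$. Put
\[
V(z,y)=\sum_{h\in\Gamma}\frac{h'(z)^2}{y-hz},
\]
and define the vector field $D_z$ on $T$ by
\begin{equation}\label{e:D}
D_zx_j=V(z,x_j),\qquad (D_zA_i)(y)=V(z,A_iy)-A_i'(y)V(z,y).
\end{equation}

\subsection{Deleting a hull}

For a small hull $K$ near $z$, let $f_K=g_{\Gamma K}$. Then $\Sigma\setminus K$ is represented by $\tau^K=(f_KAf_K^{-1},f_K(x))$. The next lemma is a form of the classical Schiffer variation; compare~\cite{Gar75}.

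\begin{lemma}\label{l:schiffer}
If $K\subset B(z,\e)$ has capacity $t$, then $f_K(y)=y+tV(z,y)+O(t\e)$ away from $\overline{\Gamma z}$. In particular, $\tau^K=\tau+tD_z+O(t\e)$. As $z$ ranges over any interval, the vectors $D_z$ span the tangent space of $T$ at $\tau$.
\end{lemma}

\begin{proof}
A small Beltrami coefficient $\mu$ supported in a fixed disk has the normalized solution~\cite{AB60}
\begin{equation}\label{e:AB}
f^\mu(y)=y+\frac1\pi\int\frac{\mu(u)}{y-u}\,d^2u+O(\|\mu\|_\infty^2).
\end{equation}
Fix a disk $B$ around $z$ whose translates have disjoint closures and avoid $\infty$. Let $\theta$ be a smooth radial function that vanishes near $z$ and equals one outside $B$. The map $k(y)=y+\theta(y)(g_K(y)-y)$ has Beltrami coefficient $t\,\bar\partial\theta(y)/(y-z)+O(t\e)$. Extend this to a $\Gamma$-invariant coefficient $\mu$.

Replacing $f^\mu$ by $f^\mu hk^{-1}g_Kh^{-1}$ in each $h(B\setminus K)$ gives a normalized conformal map from $\bbH\setminus\Gamma K$ onto $\bbH$. So $f_K=f^\mu$ outside $\Gamma B$. By Stokes' formula, the leading contribution of $hB$ to~\eqref{e:AB} is $th'(z)^2/(y-hz)$. This proves the expansion.

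Suppose a covector annihilates $D_z$ on an interval. Since $D_z$ is holomorphic in $z$, it does so on the connected set $\bbC\setminus(\Lambda\cup\Gamma x\cup\Gamma\infty)$. Any smooth path through $\tau$ is induced by a smooth family of equivariant quasiconformal maps that are the identity near $\infty$ and translations near each $x_j$. To get one, deform a Schottky fundamental domain compatibly with its side pairings. By~\eqref{e:AB}, the tangent vector of the path is $\frac1\pi\int\dot\mu(z)D_z\,d^2z$, integrated over that domain. So the covector is zero.
\end{proof}

\subsection{The divergence of the Schiffer vector field}

For a kernel $k(u,y)$ that is analytic near the diagonal, set
\[
\cT[k](z)=(\partial_u+2\partial_y)k\,\big|_{u=y=z}.
\]
On a product $F(u)P(y)$ this is the Lie derivative of the quadratic differential $F$ along the vector field $P$. Thus $\cT$ commutes with changes of coordinate, when $k$ has weights $(2,-1)$ and $\cT[k]$ has weight $2$. For $h,k\in G$, write
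\[
\Pi_{h,k}(u,y)=\frac{h'(u)^2}{k'(y)\,(ky-hu)},\qquad \Pi=\Pi_{1,1},\qquad\text{so that}\quad V=\sum_{h\in\Gamma}\Pi_{h,1}.
\]

\begin{proposition}\label{p:ghost}
We have $D_z\log\zeta_A(1)=\sum_{h\ne1}h'(z)/(z-hz)^2$. The divergence of $D_z$ with respect to $\rho(A)\,dA\,dx$ is
\begin{equation}\label{e:div}
\dv D_z=\sum_j\partial_yV(z,x_j)-\cT[V-\Pi](z)-13D_z\log\zeta_A(1)+\tfrac12D_z\log\det\Omega_A .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: The zeta function.} Let $\xi_h^\pm$ be the attracting and repelling fixed points of $h$, and put
\[
\varpi_h(z)=\frac{(\xi_h^+-\xi_h^-)^2}{(z-\xi_h^+)^2(z-\xi_h^-)^2}=\frac{(1-q_h)^2}{q_h}\,\frac{h'(z)}{(z-hz)^2}.
\]
Gardiner's formula~\cite{Gar75} states that a Beltrami coefficient $\mu$ changes $\log q_h$ to first order by $-\frac1\pi\int\mu\varpi_h$, integrated over a fundamental annulus of $h$. For $\mu$ as in Lemma~\ref{l:schiffer} and primitive $h$, this gives $D_z\log q_h=-\sum_{k\in[h]}\varpi_k(z)$. Since $\log\zeta_A(s)=-\sum_{[h]}\sum_{j\ge1}j^{-1}q_h^{js}/(1-q_h^j)$, we get
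\begin{equation}\label{e:zeta}
D_z\log\zeta_A(s)=\sum_{h\ne1}\frac{sq_h^s-(s-1)q_h^{s+1}}{(1-q_h)^2}\,\varpi_h(z).
\end{equation}
The case $s=1$ is the first claim. For~\eqref{e:div} it remains to show that the divergence on $G^r$, with respect to Haar measure, is
\begin{equation}\label{e:haar}
\dv_{dA}D_z=-D_z\log\zeta_A(2)-\cT[V-\Pi](z).
\end{equation}

\emph{Step 2: Expand the divergence.} For $h\in G$ and $p=h^{-1}\infty$,
\begin{equation}\label{e:cocycle}
\Pi_{h,h}(u,y)=\frac1{y-u}\Big(\frac{y-p}{u-p}\Big)^3,\qquad
\mathsf P_h:=\Pi_{h,h}-\Pi=\frac1{u-p}+\frac{y-p}{(u-p)^2}+\frac{(y-p)^2}{(u-p)^3}.
\end{equation}
Direct calculation gives $\cT[\mathsf P_h]=0$ and $\partial_p\mathsf P_h=3(y-p)^2/(u-p)^4$. Write $\mathsf P_h=\sum_{n=0}^2\mathsf P_h^n(u)y^n$. Let $\mathcal L_{i,n}$ be the derivative along $A_i\mapsto A_i\circ\exp(ty^n\partial_y)$. These vector fields preserve Haar measure. By~\eqref{e:D}, the coefficient of $\mathcal L_{i,n}$ in $D_z$ is $\sum_{k\in\Gamma}k'(z)^2\mathsf P^n_{A_i}(kz)$. Hence
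\[
\dv_{dA}D_z=\sum_{i=1}^r\sum_{k\in\Gamma}\sum_{n=0}^2\mathcal L_{i,n}\big[k'(z)^2\,\mathsf P_{A_i}^n(kz)\big].
\]
Since $\mathcal L_{i,n}p=-p^n$ for $p=A_i^{-1}\infty$, differentiating $\mathsf P_{A_i}$ itself contributes $-\partial_p\mathsf P_{A_i}|_{y=p}=0$.

The other terms come from the letters $A_i^{\pm1}$ of the reduced word $k$. Split $k=k_1k_2$ just after a letter $A_i$, or just before a letter $A_i^{-1}$. Varying that letter inserts $\exp(\pm ty^n\partial_y)$ between $k_1$ and $k_2$. After summing over $n$, it contributes
\begin{equation}\label{e:letter}
\pm\,k_2'(z)^2\,\cT\big[k_1'(u)^2\mathsf P_{A_i}(k_1u,y)\big](k_2z)=\pm\,\cT\big[\Pi_{A_ik,A_ik_2}-\Pi_{k,k_2}\big](z).
\end{equation}
By the second bound in~\eqref{e:schottky}, $k_1''/k_1'$ is bounded at $k_2z$, so~\eqref{e:letter} is $O(k'(z)^2)$. As $\sum_k|k|\,k'(z)^2<\infty$, we may differentiate term by term and regroup.

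\emph{Step 3: Telescope.} Consider the Cayley tree with edges $\{k,A_ik\}$. The geodesic from $1$ to $k$ runs through the suffixes of $k$, and the letter in~\eqref{e:letter} corresponds to its edge $\{k_2,A_ik_2\}$. Set $h=k_2^{-1}k$. Terms with $h=1$ vanish, because $\cT[\mathsf P_{A_i}]=0$. For $h\ne1$, define
\[
\Theta_h(j)=\cT[\Pi_{jh,j}](z),\qquad j\in G .
\]
Then~\eqref{e:letter} is the increment of $\Theta_h$ along this edge, directed away from $1$.

Fix $h\ne1$. The edge $\{k_2,A_ik_2\}$ contributes exactly when it separates $1$ from $k_2h$. Right multiplication by $h$ translates the tree along an axis. Whether or not the edge lies on that axis, $k_2h$ is on the same side of it as the end $\lim_{n\to+\infty}h^n$. So the contributing edges form the ray from $1$ to that end, and their sum telescopes.

By~\eqref{e:cocycle}, $\Theta_h(j)$ depends only on $j^{-1}\infty$, which tends to $\xi_h^-$ along the ray. The limit is therefore $\Theta_h(j)$ for any $j\in G$ sending $(\xi_h^+,\xi_h^-)$ to $(0,\infty)$. In that coordinate $h$ is multiplication by $q=q_h$, and
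\[
\cT\Big[\frac{q^2}{y-qu}\Big](u)=\frac{q^3-2q^2}{(1-q)^2}\,\frac1{u^2}.
\]
Thus $h$ contributes $\frac{q^3-2q^2}{(1-q)^2}\varpi_h(z)-\cT[\Pi_{h,1}](z)$. Summing over $h\ne1$ and comparing with~\eqref{e:zeta} at $s=2$ proves~\eqref{e:haar}.
\end{proof}

\subsection{Variation of the loop measure and of the Liouville field}

Let $\eta\in\mathcal X_\tau$, and suppose $z$ lies on a free side of a simply connected face $P$. We view $P$ as a closed disk through its uniformization. Put
\[
\fm=(H_\Sigma-H_P)(z,z).
\]
Let $U\subset P$ be a half-disk centered at $z$ in some analytic boundary chart. The errors below are uniform as long as $U$ has fixed radius and the chart stays in a compact family.

\begin{lemma}\label{l:loop}
If $K\subset B(z,\e)$ has capacity $t$, then $m_\Sigma(K,\eta)=t\fm+O(t\e)$.
\end{lemma}

\begin{proof}
This is the bubble estimate of~\cite{LW04}. For $Y\in\{P,\Sigma\}$ we have $m_Y(K,Y\setminus U)=\sum_{n\ge1}n^{-1}\operatorname{Tr}\mathsf T^n$~\cite[Section 2]{Dub09}. Here $\mathsf T$ is the kernel of Brownian motion in $Y$, run from the semicircle $\partial U$ to $K$ and back. Write $P_Y$ and $P_U$ for Poisson kernels. Up to factors $1+O(\e)$, the expected height at which Brownian motion from $y\in\partial U$ hits $K$ is $\pi tP_Y(y,z)$, and $P_U(u,y)=\pi^{-1}\operatorname{Im}(u)H_U(z,y)$ for $u\in K$. Therefore
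\[
\operatorname{Tr}\mathsf T=t\int_{\partial U}H_U(z,y)P_Y(y,z)\,|dy|+O(t\e)=t(H_Y-H_U)(z,z)+O(t\e).
\]
The higher traces sum to $O(t^2)$. Subtract the formula for $P$ from the one for $\Sigma$.
\end{proof}

\begin{lemma}\label{l:local}
Let $K\subset U$ be a small concentric half-disk in the chart of $U$, with capacity $t$ in the coordinate $z$. There is a positive function $R$ of the field near the semicircle $\partial U$, and there are constants $c_P,c_\Sigma$, such that on the $\sigma$-algebra of the field outside $U$,
\[
\LF_{Y\setminus K}=c_Y\,R\,\LF_Y,\qquad Y\in\{P,\Sigma\}.
\]
The same holds with insertions outside $\overline U$. Moreover,
\begin{equation}\label{e:J}
\frac{c_P}{c_\Sigma}=1+t\Big[\Big(\frac c2-13\Big)\fm+\frac12D_z\log\det\Omega_A\Big]+o(t).
\end{equation}
\end{lemma}

\begin{proof}
The bracket is a quadratic differential in $z$, and capacity transforms inversely to first order. So we may compute in the chart $u$ of $U$, in which $U$ and $K$ have radii $r_0$ and $\sqrt t$.

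\emph{Step 1: The Gaussian factor.} Let $\sum_na_n\operatorname{Re}u^n$ be the harmonic extension of $X$ from the semicircle to $U$, with Neumann condition on the diameter. Extending to $U\setminus K$ instead lowers the Dirichlet energy by $4\pi\mathcal A$, where
\[
\mathcal A=\frac14\sum_{n\ge1}\frac{n\,a_n^2\,t^n}{1+(t/r_0^2)^n}.
\]
Hence $\mathsf N_{Y\setminus K}=e^{\mathcal A}\,\mathsf N_Y/\bbE_Y[e^{\mathcal A}]$ outside $U$. The covariance of $(a_n)$ is dominated by its value for the free boundary GFF on $U$. So $\log\bbE_Y[e^{\mathcal A}]=\frac t4\bbE_Y[a_1^2]+O(t^2)$, uniformly in $Y$.

Let $G_Y$ be the covariance of the free boundary GFF. The $L^2$ one-forms split orthogonally into exact forms, conjugates of differentials of functions vanishing on the boundary, and the span of the $\omega_i$. The kernels of the three projections sum to zero off the diagonal. On the boundary this reads
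\[
\partial_x\partial_yG_\Sigma(x,y)=-2H_\Sigma(x,y)-2\pi\sum_{i,j}(\Omega^{-1})_{ij}\,\omega_i(x)\omega_j(y).
\]
The same holds for $P$, without the last sum. Each harmonic form minimizes energy in its cohomology class, so the formula for $\mathcal A$ also gives $D_z\Omega_{ij}=-\pi\omega_i(z)\omega_j(z)$. Since $\bbE_\Sigma[a_1^2]-\bbE_P[a_1^2]=\partial_x\partial_y(G_\Sigma-G_P)(z,z)$, we obtain
\begin{equation}\label{e:gauss}
\log\frac{\bbE_\Sigma[e^{\mathcal A}]}{\bbE_P[e^{\mathcal A}]}=-\frac t2\fm+\frac t2D_z\log\det\Omega_A+o(t).
\end{equation}

\emph{Step 2: The curvature factor.} Choose smooth metrics $g_Y$ equal to $|du|^2$ on $U$. Choose smooth metrics $g_Y'$ on the bordered surfaces $Y\setminus K$ that agree with each other in $U$, and agree with $g_Y$ outside a smaller half-disk $U'$. Given the field outside $U$, the conditional expectation of the curvature weight from inside $U$ does not depend on $Y$, both before and after deleting $K$. This gives the first claim, with
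\[
c_Y=\big(\mathsf D(g_Y')/\mathsf D(g_Y)\big)^{3Q^2}\big/\,\bbE_Y[e^{\mathcal A}].
\]

The quantity $-\log\det\Delta_g$ is the zeta-regularized total mass of Brownian loops~\cite{Dub09,APPS22}. In the alternating sum of the four heat traces, loops inside $U$ cancel between $P$ and $\Sigma$. Loops avoiding $U'$ cancel between $Y$ and $Y\setminus K$. The remaining loops have finite mass, which does not depend on the metrics. The integrals of $k_g$ cancel as well. Thus
\[
\log\frac{\mathsf D(g_P')\,\mathsf D(g_\Sigma)}{\mathsf D(g_P)\,\mathsf D(g_\Sigma')}=m_P(K,P\setminus U)-m_\Sigma(K,\Sigma\setminus U)=-m_\Sigma(K,\eta).
\]
Now~\eqref{e:J} follows from Lemma~\ref{l:loop}, from~\eqref{e:gauss}, and from $3Q^2+\frac12=13-\frac c2$.
\end{proof}

\section{Conformal welding and multiple SLE}\label{s:proof}

Call a link pattern \emph{fine} if its faces are disks, no arc has the same face on both sides, and no two faces share more than one arc. We first prove Theorem~\ref{t:main} for fine patterns, and remove this assumption in Section~\ref{s:general}. A fine pattern with $N=1$ is covered by Theorem~A and Proposition~\ref{p:critical}. So let $\alpha$ be fine with $N\ge2$.

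Let $\mathcal D_e$ be the disk formed by the arc $e$ and its two faces, excluding their other arc sides. Theorem~A in each $\mathcal D_e$ shows that the welding exists, and removability shows that it is unique. Let $W$ be the uniform embedding of $\Wd_\alpha$.

\subsection{The field and the curves given the moduli}

\begin{proposition}\label{p:factor}
There is a locally finite measure $\lambda$ on $T$ such that $W=\lambda(d\tau)\,\LF_\tau\times\mSLE_\tau$.
\end{proposition}

\begin{proof}
For each $e$, Theorem~A gives the following way to sample $\Wd_\alpha$, up to a constant. Sample $\mathcal D_e$ with a Liouville field having two $\beta$-insertions, and an independent SLE $\eta_e$ between them. Sample the other corners from $\nu_\phi$. Then sample the other faces given the lengths of the remaining arc sides of $\mathcal D_e$, and weld. As $\alpha$ is fine, these sides belong to distinct arcs, so their lengths are unconstrained.

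The later steps use neither $\eta_e$ nor the field away from those sides. Therefore $W$ is invariant under resampling $\eta_e$ as chordal SLE in $\mathcal D_e$. Given $(\tau,\eta)$, it is also invariant under $\mathcal R_O$ for all $O$ relatively compact in $\mathcal D_e$. This holds first for a countable exhausting family of sets $O$, and then for their subsets by the tower property.

\emph{Step 1: The field.} Let $W_{\tau,\eta}$ be a $\sigma$-finite disintegration of $W$. Let $O_1$ be a union of disjoint regular neighborhoods of the curves, and let $O_2$ be the complement of a union of thinner closed ones. Then $W_{\tau,\eta}$ and $\LF_\tau$ are both invariant under $\mathcal R_{O_1}$ and $\mathcal R_{O_2}$.

After applying $\mathcal R_{O_2}$, the field near the compact set $\Sigma\setminus O_1\subset O_2$ is absolutely continuous with respect to $\LF_\tau$, by local absolute continuity of the GFF. Applying $\mathcal R_{O_1}$ next shows that $W_{\tau,\eta}\ll\LF_\tau$. For $i=1,2$, the density is a function of the field outside $O_i$. By a partition of unity, it is invariant under adding any smooth function to $\phi$. So it is constant, by the zero-one law for Gaussian measures and the ergodicity of translations of $\bbR$. Hence $W=M(d\tau,d\eta)\,\LF_\tau(d\phi)$ for a $\sigma$-finite measure $M$.

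\emph{Step 2: The curves.} Disintegrate $M$ into measures $M_\tau$ on $\mathcal X_\tau$. Both $M_\tau$ and, by~\eqref{e:cascade}, $\mSLE_\tau$ are invariant under resampling any one curve. Resampling each curve once shows that $M_\tau$ is absolutely continuous with respect to the product of the one-curve measures~\eqref{e:msle}. Hence $M_\tau\ll\mSLE_\tau$, and for each $e$ the density a.e.\ does not depend on $\eta_e$.

In a system of tubes, $\mSLE_\tau$ is equivalent to a product measure, so the density is constant there. Two systems containing a common $\eta$ contain a common smaller system, and $\mathcal X_\tau$ is connected. So the density is constant on $\mathcal X_\tau$, and $M=\lambda(d\tau)\,\mSLE_\tau$.

\emph{Step 3: Local finiteness.} Let $E_\delta$ be the event that every side of every face has length in $[\delta,1/\delta]$. The length density in Proposition~\ref{p:critical} gives $\Wd_\alpha(E_\delta)<\infty$. There are at least three marked points, so $G$ acts properly on $T$. Thus $W(E_\delta,\ \tau\in\mathcal C)<\infty$ for compact $\mathcal C$. It suffices to show that near each $\tau_0$, the mass $(\LF_\tau\times\mSLE_\tau)(E_\delta)$ is bounded below for some $\delta$.

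Fix lifted tubes $U_e'\Subset U_e$ for $\tau_0$. For nearby $\tau$, move them to the new endpoints by M\"obius maps close to the identity. For curves in the $U_e'$, the loop term in~\eqref{e:msle} is uniformly bounded. Next, restrict the additive constant of the field to $[0,1]$. This gives a part of $\LF_\tau$ with mass bounded below, whose mean and covariance depend continuously on $\tau$. In each tube, and in each of finitely many boundary charts, the Markov property writes $\phi$ as a field whose law does not depend on $\tau$ plus a continuous function. These functions are tight on compact subsets, uniformly in $\tau$. So the side lengths are uniformly tight in $(0,\infty)$, which gives the lower bound.
\end{proof}

\subsection{The law of the moduli}

\begin{proposition}\label{p:moduli}
The measure $\lambda$ is a constant multiple of $\rho(A)\,dA\,dx$.
\end{proposition}

\begin{proof}
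\emph{Step 1: Test functions.} Fix a face $P$, identified with one of its lifts, and a free side $I$ of this lift. Let $T^\circ$ be the open set of $\tau$ for which $\infty$ lies in the interior of a lift of a different free side of $\Sigma$. Every $G$-orbit meets $T^\circ$. For $\tau\in T^\circ$, the interval $I=I(\tau)$ is bounded, and Section~\ref{s:schiffer} applies to each $z$ in its interior.

Sample a uniformization $\chi:P\to\bbH$ from Haar measure, and write $\mathsf w=(\tau,\eta,\chi)$. This extends $\mSLE_\tau$ to a measure $\widehat\mSLE_\tau$, and $M$ to $\widehat M=\lambda(d\tau)\,\widehat\mSLE_\tau$. Let $s,s'$ be the images under $\chi$ of the left and right endpoints of $I$. We use test functions
\[
\Phi(\mathsf w,z)=\Xi(\tau,z)\,\theta\big(s,\chi(z),s',\chi'(z)\big).
\]
Here $\Xi$ is smooth with compact support in $\{\tau\in T^\circ,\ z\in\operatorname{int}I(\tau)\}$, and $\theta\ge0$ is smooth with compact support in $\{s<w<s'\}\times(0,\infty)$.

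Call a set of pairs $(\mathsf w,z)$ \emph{bounded} if the arguments of $\Xi$ and $\theta$ stay in compact subsets of these domains. On a bounded set, reflection and Koebe's theorems show that the curves stay a fixed distance from $z$, and that $\chi$ ranges over a compact family of charts near $z$. Bounded sets have finite measure, by Proposition~\ref{p:factor} and~\eqref{e:bound}. So the expansions of Section~\ref{s:schiffer} are uniform on them and may be integrated.

Deleting a hull $K$ near $z$, while keeping the frames of $\Sigma$ and of $P$, gives
\[
\mathsf w^K=(\tau^K,f_K(\eta),\chi^K),\qquad \chi^K=g_{\chi(K)}\circ\chi\circ f_K^{-1}.
\]
Suppose $K$ has capacity $t$ and radius $O(\sqrt t)$. Apply Lemma~\ref{l:schiffer} on a circle around $z$, and then Cauchy's formula. We find that near $z$,
\begin{equation}\label{e:v}
\chi^K(y)=\chi(y)-t\chi'(y)v(z,y)+o(t),\qquad v(z,y)=V(z,y)-\frac{\chi'(z)^2}{\chi'(y)(\chi(y)-\chi(z))}.
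\end{equation}
The poles of $v$ at $y=z$ cancel. It follows that $\Phi(\mathsf w^K,z)=\Phi(\mathsf w,z)+t\,\dot\Phi(\mathsf w,z)+o(t)$, where $\dot\Phi$ is bounded and does not depend on the shape of $K$.

Below, $K$ is prescribed either in the coordinate $z$ or in the coordinate $\chi$. Build the interpolation of Lemma~\ref{l:schiffer} in that coordinate. The uniformizations before and after deletion then differ by normalized quasiconformal maps which, like their inverses, have dilatation $1+O(t)$. So for small $t$, $\mathsf w^K$ can lie in the support of the test function only if $\mathsf w$ lies in a fixed bounded set.

\emph{Step 2: Delete a hull in the coordinate of the face.} Fix $w\in\bbR$ and concentric half-disks $K_0\subset U_0$ centered at $w$. Put $z=\chi^{-1}(w)$, $K=\chi^{-1}(K_0)$ and $U=\chi^{-1}(U_0)$. We work on the event that $\overline U$ avoids the arc sides and that its translates avoid the base point of the frame of $\Sigma$.

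We can sample $(\mathsf w,\phi)$ by starting with the field of $P$, which has law $\LF_\bbH$ in the coordinate $\chi$. We then sample its corners, the other faces and the frame of $\Sigma$. On our event these later steps involve only the surface outside $U$; for the frame, see Section~\ref{s:frames}. By Lemma~\ref{l:local}, weighting by $c_PR$ turns the field outside $U_0$ into that of $\LF_{\bbH\setminus K_0}$, which $g_{K_0}$ maps to $\LF_\bbH$. So this weighting, followed by deletion of $K$, reproduces the law of the configuration and of the field outside $U$.

On the other hand, given $\mathsf w$, the field has law $\LF_\tau$. By Lemma~\ref{l:local}, the same operation turns it into $\frac{c_P}{c_\Sigma}\prod_jf_K'(x_j)^{1-b}\,\LF_{\tau^K}$ outside $U$. Comparing the two descriptions gives
\begin{equation}\label{e:exact}
\int\Psi\,d\widehat M=\int\Psi(\mathsf w^K)\,\frac{c_P}{c_\Sigma}\prod_jf_K'(x_j)^{1-b}\;\widehat M(d\mathsf w)
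\end{equation}
for all integrable $\Psi$ supported in the image of our event.

Take $\Psi(\mathsf w)=\chi'(z)\Phi(\mathsf w,z)$ with $z=\chi^{-1}(w)$, which is allowed if $U_0$ is small. By~\eqref{e:v}, deletion moves $z$ by $tv(z,z)$ and multiplies $\chi'(z)$ by $1-t\,\partial_yv(z,z)$, to first order. Here $t$ is $\chi'(z)^{-2}$ times the capacity of $K_0$, again to first order. Differentiate~\eqref{e:exact} in the capacity of $K_0$, and integrate over $dw=\chi'(z)\,dz$. Using~\eqref{e:J}, we get
\begin{equation}\label{e:ibp}
\iint\Big[\dot\Phi+v\,\partial_z\Phi-(\partial_yv)\Phi+\Big(\big(\tfrac c2-13\big)\fm+\tfrac12D_z\log\det\Omega_A+(1-b)\mathsf v\Big)\Phi\Big]dz\,d\widehat M=0,
\end{equation}
where $\mathsf v=\sum_j\partial_yV(z,x_j)$, and $v$ and $\partial_yv$ are evaluated at $(z,z)$.

Integration by parts in $z$ replaces the second and third terms by $-\cT[v]\Phi$. With $a_2=\chi''/\chi'$ and $a_3=\chi'''/\chi'$ at $z$, Taylor expansion gives
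\[
\frac1{y-z}-\frac{\chi'(z)^2}{\chi'(y)(\chi(y)-\chi(z))}=\frac32a_2+\Big(\frac23a_3-\frac74a_2^2\Big)(y-z)+O\big((y-z)^2\big).
\]
Applying $\cT$ yields $\frac{13}6\operatorname{Sch}\chi$, where $\operatorname{Sch}\chi=a_3-\frac32a_2^2$ is the Schwarzian derivative. Next,
\[
H_\Sigma(z,y)=\sum_{h\in\Gamma}\frac{h'(z)}{(y-hz)^2},\qquad H_P(z,y)=\frac{\chi'(z)\chi'(y)}{(\chi(y)-\chi(z))^2}.
\]
So $\fm=D_z\log\zeta_A(1)-\frac16\operatorname{Sch}\chi$ by Proposition~\ref{p:ghost}, and
\[
\cT[v]=\cT[V-\Pi]+13D_z\log\zeta_A(1)-13\fm .
\]
Substituting this and~\eqref{e:div} into~\eqref{e:ibp} leaves
\begin{equation}\label{e:face}
\iint\Big[\dot\Phi+\Big(\frac c2\fm-b\,\mathsf v+\dv D_z\Big)\Phi\Big]dz\,d\widehat M=0 .
\end{equation}

\emph{Step 3: Delete a hull in the coordinate of $\Sigma$.} Fix $z$, and let $\tau_t$ be the flow of $D_z$ from $\tau$. Solve the Loewner equation $\partial_tf_t(y)=V_{\tau_t}(z,f_t(y))$. By~\eqref{e:D} and uniqueness for ordinary differential equations, $f_t$ carries $\tau$ to $\tau_t$. Its hull is therefore $\Gamma$-invariant. It has the form $\Gamma K_t$ with $K_t\subset B(z,C\sqrt t)$, since $V(z,y)-(y-z)^{-1}$ is bounded near a fundamental domain containing $z$. By Lemma~\ref{l:schiffer}, $K_t$ has capacity $t+o(t)$.

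Put $u(\tau,z)=\int\Phi\,d\widehat\mSLE_\tau$. By~\eqref{e:res}, conformal covariance and the locality of the measure on frames,
\[
u(\tau_t,z)=\prod_jf_t'(x_j)^{-b}\int e^{\frac c2m_\Sigma(K_t,\eta)}\,\Phi(\mathsf w^{K_t},z)\;\widehat\mSLE_\tau(d\mathsf w).
\]
The difference quotients at $t=0$ are bounded, locally uniformly in $(\tau,z)$. Hence $u$ is Lipschitz along flow lines, and by Lemma~\ref{l:loop} its right derivative along them is
\[
D_zu=\int\Big[\dot\Phi+\Big(\frac c2\fm-b\,\mathsf v\Big)\Phi\Big]d\widehat\mSLE_\tau .
\]
Write $u=\Xi u_0$, where $u_0=\int\theta\,d\widehat\mSLE_\tau$. Then~\eqref{e:face} becomes
\begin{equation}\label{e:pde}
\iint\big[u_0\dv(\Xi D_z)+\Xi\,D_zu_0\big]\,dz\,\lambda(d\tau)=0\qquad\text{for all }\Xi .
\end{equation}

\emph{Step 4: Solve the equation.} Fix $(\tau_0,z_0)$ with $D_{z_0}\ne0$ at $\tau_0$. We can choose $\theta$ so that $u_0>0$ nearby. Indeed, confine the curves to tubes that avoid a disk around $z_0$. For $(s,\chi(z),s')$ near $(-1,0,1)$, Koebe's theorem then bounds $\chi'(z)$ above and below.

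Take local coordinates $(t,y)$ on the space of pairs $(\tau,z)$ in which $D_z=\partial_t$. Let $\varrho$ be the density of $\rho\,dA\,dx\,dz$ in these coordinates, and disintegrate $\varrho^{-1}(\lambda\times dz)$ into measures $\lambda_y(dt)$. By~\eqref{e:pde}, for almost every $y$,
\[
\partial_t(u_0\lambda_y)=(\partial_tu_0)\,\lambda_y
\]
in distributions. The right side is a measure, so $u_0\lambda_y$ has a density of bounded variation. Since $u_0$ is positive and Lipschitz in $t$, the equation then shows that $\lambda_y$ has an absolutely continuous density, with derivative zero.

Thus the distribution $\lambda/(\rho\,dA\,dx)$ is annihilated by $D_z$ wherever $D_z\ne0$. By Lemma~\ref{l:schiffer}, it is locally constant on $T^\circ$. It is also $G$-invariant, because $W$ is invariant and $\LF_\tau\times\mSLE_\tau$ has weight one at each $x_j$. Since $T/G$ is connected, it is constant. The constant is positive because $W\ne0$.
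\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}\label{s:general}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Propositions~\ref{p:factor} and~\ref{p:moduli} prove the theorem for fine patterns. Let $\alpha$ be arbitrary. Add arcs until all faces are disks, and then add a parallel copy on each side of every arc. The resulting pattern $\alpha'\supset\alpha$ is fine. For each face $F$ of $\alpha$, the new arcs in $F$ form a fine pattern $\alpha_F$ on $F$. Write $\eta'$ for the new curves and $x'$ for their endpoints.

\emph{Step 1: Two descriptions of $\Wd_{\alpha'}$.} First weld only the new arcs. Apply the theorem to each $\alpha_F$, and place the corners of $F$ by quantum length. Up to a constant, $\Wd_{\alpha'}$ is then given by the formula defining $\Wd_\alpha$, with the Liouville field of each face replaced by
\begin{equation}\label{e:decor}
\LF^{(\beta,x')}(d\phi)\;\mSLE_F(d\eta')\;dx' .
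\end{equation}
Second, apply the theorem to $\alpha'$ and use~\eqref{e:cascade}. Up to a constant, $\Wd_{\alpha'}$ is the right side of~\eqref{e:main} for $\alpha$, with further $\beta$-insertions at $x'$ and the further factor $\mSLE_{\Sigma\setminus\eta}(d\eta')\,dx'$. The conformal weights at each $x_j'$ add up to one. So we may compute these factors in uniform embeddings of the faces, exactly as in~\eqref{e:decor}.

\emph{Step 2: Remove the new arcs.} In both descriptions, sample $\e>0$ from Lebesgue measure and weight by a measurable function $\mathsf k\ge0$. This function depends on $\e$, $x'$, $\eta'$ and the embedded faces with their corners, but not otherwise on the field. We require $\mathsf k$ to vanish unless the closed half-disks of radius $\e$ around the $x_j'$ embed disjointly in the faces and avoid the arc sides of $\alpha$. We normalize it so that, for all faces and corners,
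\[
\int\mathsf k\;d\e\prod_F\mSLE_F(d\eta')\,dx'=1 .
\]

Now remove each insertion at $x_j'$ by inverting~\eqref{e:insert}, and forget $\e$, $x'$ and $\eta'$. This does not change the field near the arc sides of $\alpha$. So it commutes with placing the corners and with welding along $\alpha$, and that welding still exists and is unique. The first description becomes a multiple of $\Wd_\alpha$, and the second becomes a multiple of the right side of~\eqref{e:main}.
\end{proof}

\end{document}
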